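\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\name}[1]{\underset{\sim}{#1}}
\newcommand{\forces}{\Vdash}
\newcommand{\vare}{\varepsilon}
\newcommand{\cf}{{\rm cf}}
\newcommand{\supp}{{\rm supp}}
\newcommand{\sz}{{\rm sz}}
\newcommand{\Cov}{{\rm Cov}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bL}{{\mathbf L}}
\newcommand{\bV}{{\mathbf V}}
\newcommand{\bW}{{\mathbf W}}
\newcommand{\bX}{{\mathbf X}}
\newcommand{\bY}{{\mathbf Y}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
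\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\begin{document}

\title{Cardinality quantifiers without compactness at limit cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Assuming GCH, for a regular uncountable cardinal $\Lambda$ we construct a
cofinality preserving forcing notion $\bbP$ such that
\[\begin{array}{l}
\forces_{\bbP}\mbox{`` $2^{\aleph_0}=\Lambda^+$ and for every uncountable
  limit cardinal $\aleph_\alpha<2^{\aleph_0}$}\\
\qquad\mbox{the logic $L(Q_\alpha)$ is neither countably compact}\\
\qquad\mbox{nor recursively axiomatizable ''.}
\end{array}\]
Thus the compactness and the completeness theorems for the quantifier
``there are at least $\aleph_\omega$ many'' are independent of ZFC, and the
strong limit assumption in Keisler's theorem of 1968 cannot be removed. No
large cardinals are used. For $L(Q_\omega)$ the failure is also consistent
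with CH.
\end{abstract}

\maketitle

\section{Introduction}
Shelah \cite{Sh:522} introduced a rank measuring how many times the points
of a finite subset of a model can be duplicated, and he used it in two
ways. The first concerns Borel sets with large squares but no perfect
squares. It was continued by Ros{\l}anowski and Shelah \cite{RoSh} for
overlapping translations. The second concerns models of size at most
continuum. It goes back to the theorem
$(\aleph_\omega,\aleph_0)\to(2^{\aleph_0},\aleph_0)$ of \cite{Sh:49}, and in
\cite[Section 2]{Sh:522} it leads to sufficient conditions for transfer and
compactness when several cardinalities are prescribed. We follow the second
line and ask whether compactness must hold below the continuum.

The basic case is Mostowski's logic $L(Q_\alpha)$ from \cite{Mo57}, in which
$Q_\alpha x\,\varphi$ says that at least $\aleph_\alpha$ elements satisfy
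$\varphi$. By the work of Fuhrken \cite{Fu65}, Vaught \cite{Va64} and
Keisler \cite{Ke70}, the logic $L(Q_1)$ is countably compact and recursively
axiomatizable. Keisler \cite{Ke68} proved the same for $L(Q_\alpha)$ whenever
$\aleph_\alpha$ is a singular strong limit cardinal. Under $\bV=\bL$ all the
logics $L(Q_\alpha)$ with $\alpha>0$ are countably compact. It is an old
question whether these theorems hold in ZFC for every $\alpha>0$; see
Schmerl \cite[p.~199]{Sc85}, and see \cite{FOM} for its status in 2022. The
closest earlier result is due to Shelah \cite{Sh:604}, who showed that the
pairs $(\aleph_4,\aleph_0)$ and $(\aleph_2,\aleph_0)$ may fail to be
countably compact. This gives an incompact logic with several cardinality
quantifiers, but it says nothing about a single one.

If no cardinal is inaccessible in $\bL$, then all pairs $(\mu^+,\mu)$ are
countably compact (see the introduction of \cite{Sh:604}), and hence so are
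all the logics $L(Q_{\beta+1})$. A counterexample which needs no large
cardinals must therefore have a limit index $\alpha$. We show that the
first such index, $\alpha=\omega$, already works, and so do all the others.
We give a first order sentence $\psi$ with a linear order $<$ and a unary
predicate $N$. Say that $\psi$ {\em defines $\omega$ at $\lambda$\/} if
$\psi$ has a $\lambda$--like model and $(N,<)\cong(\omega,<)$ in every such
model. If this happens for $\lambda=\aleph_\alpha$, then $L(Q_\alpha)$ is
not countably compact and its set of valid sentences is $\Pi^1_1$--hard.
Starting with a model of GCH we obtain cofinality preserving extensions of
two kinds.
\begin{itemize}
\item The continuum is as large as we wish, and $\psi$ defines $\omega$ at
  every uncountable limit cardinal below it. In this model, for singular
  $\aleph_\alpha$, the logic $L(Q_\alpha)$ is countably compact if and only
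  if $\aleph_\alpha$ is a strong limit cardinal (Corollary \ref{corA}).
\item The sentence $\psi$ defines $\omega$ at a given uncountable cardinal
  $\lambda$ of countable cofinality, and GCH still holds below a given
  regular $\theta<\lambda$ (Corollary \ref{corB}).
\end{itemize}
In the first model the two-cardinal picture of \cite{Sh:49} also breaks down
for three cardinals, however large the gaps are. For instance, the triple
$(\aleph_{\omega+\omega},\aleph_\omega,\aleph_0)$ is not countably compact
there (Corollary \ref{corthree}).

Several ideas are borrowed. The plan of omitting each member of an infinite
list of finite configurations, in such a way that no single object omits
them all, comes from \cite{Sh:604}. A similar use of a nonstandard natural
number appears in Shelah and V\"a\"an\"anen \cite{ShVa}. Our forcing notion
is built on Baumgartner's forcing for strongly almost disjoint families
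\cite[Section 6]{Ba76}. To it we add small approximations of the kind used
in \cite{Sh:522} and \cite{RoSh}. The new points are the configurations
(finite sets connected in two graphs at once) and the proof that the whole
forcing, including Baumgartner's part, lets us amalgamate conditions along a
wheel.

Section 2 introduces the combinatorial principles, and Section 3 expresses
them by the sentence $\psi$. The forcing notion and the consistency results
are in Section 4. The proofs use only textbook facts on forcing and
$\Delta$--systems, as in Jech \cite{J}. Keisler's theorem is quoted only for
the positive half of the independence.
\medskip

\noindent{\bf Notation}:\qquad As in \cite{RoSh}, $p\leq q$ means that the
condition $q$ is stronger than $p$, and names carry a tilde below.
\begin{enumerate}
\item The letters $\theta,\kappa,\lambda,\mu,\nu,\chi,\Lambda$ denote
  infinite cardinals.
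\item A linear order is {\em $\lambda$--like\/} if it has size $\lambda$
  and each element has fewer than $\lambda$ predecessors. A model is
  $\lambda$--like if its order $<$ is.
\item A logic, or a class of models, is {\em countably compact\/} if every
  countable theory has a model (in the class) provided that each of its
  finite subsets has one.
\item A forcing notion is {\em $\theta$--closed\/} if increasing sequences
  of length $<\theta$ have upper bounds.
\end{enumerate}

\section{The loose pairs}
An {\em incidence relation\/} is a set $E\subseteq X\times Y$. We call the
members of $X$ {\em points\/} and the members of $Y$ {\em lines}, and we put
$E^y=\{x:(x,y)\in E\}$. If $x\in E^y$, then $x$ {\em lies on $y$ in $E$}. If
$E^y\neq\emptyset$, then $y$ {\em occurs in $E$}.

\begin{definition}
\label{loose}
Let $F=(F_0,F_1)$ be a pair of incidence relations.
\begin{enumerate}
\item For $j<2$, a {\em $j$--link\/} is a pair of distinct points which lie
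  on a common line in $F_j$.
\item A finite set $w$ of points is {\em $F$--tied\/} if $|w|\geq 2$ and,
  for each $j<2$, the $j$--links contained in $w$ form a connected graph
  with vertex set $w$.
\item For $n\leq\omega$, the pair $F$ is {\em $n$--loose\/} if no line
  occurs in both $F_0$ and $F_1$, and there is no $F$--tied set of size at
  most $n$.
\end{enumerate}
\end{definition}

\begin{observation}
\label{obs}
\begin{enumerate}
\item Being $n$--loose is preserved by shrinking $F_0,F_1$ and by directed
  unions.
\item Suppose that $F'$ is $n$--loose, and that a map $\Phi$ sends points to
  points, lines to lines, and $F_j$ into $F'_j$ for $j<2$. Then no line
  occurs in both $F_0$ and $F_1$, and $\Phi$ is constant on every $F$--tied
  set of size at most $n$.
\end{enumerate}
\end{observation}

\begin{proof}
For (2), note that the image of a $j$--link is a $j$--link or a single
point. So the image of an $F$--tied set is $F'$--tied or a singleton.
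\end{proof}

A large tied set need not contain a small one. The standard example is a
wheel.

\begin{lemma}
\label{wheel}
For every $n<\omega$ there are $m\geq 3$ and edge-disjoint connected graphs
$H_0,H_1$ on $\{0,\ldots,m\}$ such that no set $w$ with $2\leq|w|\leq n$
induces connected subgraphs of both $H_0$ and $H_1$.
\end{lemma}

\begin{proof}
Let $m=\max(n,3)$ and put
\[H_0=\big\{\{k,k+1\}:k<m\big\},\qquad
H_1=\big\{\{k,m\}:k<m-1\big\}\cup\big\{\{0,m-1\}\big\}.\]
These are edge-disjoint spanning trees. Their union is the wheel with rim
$0,\ldots,m-1$ and hub $m$. A set of $r\geq 2$ vertices which is connected
in both trees spans at least $2r-2$ edges of the wheel. The whole rim spans
only $m<2m-2$ edges. A proper subset of the rim of size $r$ spans at most
$r-1$ edges. A proper subset of the wheel of size $r$ which contains the hub
spans at most $(r-1)+(r-2)$ edges. So only the whole vertex set is connected
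in both trees, and it has more than $n$ elements.
\end{proof}

\begin{definition}
\label{cov}
For $n\leq\omega$ let $\Cov_n(\nu,\mu,\chi)$ be the following statement.
There are a relation $E\subseteq\mu\times\nu$ and a family of at most $\chi$
many $n$--loose pairs of subsets of $\mu\times\nu$ such that
\begin{enumerate}
\item[(a)] $|E^y|=\mu$ for every $y<\nu$, and
\item[(b)] if $y\neq y'$ and $x\in E^y\cap E^{y'}$, then some pair
  $(F_0,F_1)$ from the family satisfies $(x,y)\in F_0$ and $(x,y')\in F_1$.
\end{enumerate}
\end{definition}

The statement $\Cov_n(\nu,\mu,\chi)$ remains true if we decrease $n$ or
$\nu$, or if we increase $\chi$. For $n\geq 2$ it implies that
$|E^y\cap E^{y'}|\leq\chi$ whenever $y\neq y'$, because two common points
served by the same pair would form a tied set. This is why strongly almost
disjoint families enter the construction.

\section{The sentence}
The vocabulary of $\psi$ consists of binary predicates $<$ and $\epsilon$, a
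unary predicate $N$, a unary function $\sz$, a $4$--ary function $g$, and
$5$--ary predicates $R_0,R_1$. We write $[a]=\{x:x<a\}$, and we say that an
element $w$ {\em codes\/} the set $\hat{w}=\{x:x\mathrel{\epsilon}w\}$.

\begin{definition}
\label{psi}
Let $\psi$ be the first order sentence expressing the following demands.
\begin{enumerate}
\item[$(\circledast)_1$] The relation $<$ is a linear order without a last
  element, and $N$ is an initial segment with a least element $0$. Every
  $n\in N$ has an immediate successor $n+1\in N$.
\item[$(\circledast)_2$] The function $\sz$ takes values in $N$. Some $w$
  with $\sz(w)=0$ codes the empty set. For all $w$ and $x$, some $w'$ with
  $\sz(w')\leq\sz(w)+1$ codes $\hat{w}\cup\{x\}$.
\item[$(\circledast)_3$] For every $n\in N$ there is $c$ such that the
  following hold for arbitrarily large $a$. Here
  $F_{i,j}=\{(x,y):R_j(n,a,i,x,y)\}$ and $E^y=\{g(n,a,y,x):x<a\}$.
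  \begin{enumerate}
  \item[(a)] For every $y$, the function $g(n,a,y,\cdot)$ maps $[a]$
    one-to-one into $[a]$.
  \item[(b)] If $y\neq y'$ and $x\in E^y\cap E^{y'}$, then
    $(x,y)\in F_{i,0}$ and $(x,y')\in F_{i,1}$ for some $i<c$.
  \item[(c)] If $i<c$, then no line occurs in both $F_{i,0}$ and $F_{i,1}$.
  \item[(d)] If $i<c$, $\sz(w)\leq n$ and $|\hat{w}|\geq 2$, then there are
    $v$ and $j<2$ such that the sets $\hat{w}\cap\hat{v}$ and
    $\hat{w}\setminus\hat{v}$ are non-empty and no set $(F_{i,j})^y$ meets
    both of them.
  \end{enumerate}
\end{enumerate}
\end{definition}

\begin{proposition}
\label{defines}
Let $\lambda$ be an uncountable limit cardinal. Assume that
\begin{enumerate}
\item[(i)] for every $n<\omega$ there is $\chi<\lambda$ such that
  $\Cov_n(\lambda,\mu,\chi)$ holds for arbitrarily large $\mu<\lambda$, and
\item[(ii)] for every $\chi<\lambda$ the statement
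  $\Cov_\omega(\lambda,\mu,\chi)$ fails for all sufficiently large
  $\mu<\lambda$.
\end{enumerate}
Then $\psi$ defines $\omega$ at $\lambda$.
\end{proposition}

\begin{proof}
To get a $\lambda$--like model, take the universe $\lambda$ with its usual
order and put $N=\omega$. Let the elements of $\lambda$ code exactly the
finite subsets of $\lambda$, and let $\sz(w)=|\hat{w}|$. Given $n<\omega$,
let $c$ be the cardinal $\chi$ from (i). For each cardinal $a<\lambda$ such
that $\Cov_n(\lambda,a,c)$ holds, interpret $g(n,a,\ldots)$ and
$R_j(n,a,\ldots)$ according to a witness. Clause (d) holds because a finite
set which is not tied can be cut in two by one of the two graphs.

Now take any $\lambda$--like model of $\psi$, and suppose that $(N,<)$ is
not isomorphic to $\omega$. Then some $n\in N$ lies above all of
$0,1,2,\ldots$. Let $c$ be given by $(\circledast)_3$ for this $n$ and put
$\chi=|[c]|+\aleph_0<\lambda$. The sizes of the sets $[a]$ are unbounded in
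$\lambda$. So we may choose $a$ as in $(\circledast)_3$ for which
$\mu=|[a]|$ is large enough for (ii). By $(\circledast)_2$, every finite set
has a code $w$ with $\sz(w)\leq n$. Hence, by (c) and (d), the pairs
$(F_{i,0},F_{i,1})$ for $i<c$ are $\omega$--loose. Their restrictions to the
points in $[a]$, together with the sets $E^y$, witness
$\Cov_\omega(\lambda,\mu,\chi)$. This contradicts (ii).
\end{proof}

\begin{corollary}
\label{logic}
If $\psi$ defines $\omega$ at $\aleph_\alpha$, then $L(Q_\alpha)$ is not
countably compact and its set of valid sentences is $\Pi^1_1$--hard. In
particular, $L(Q_\alpha)$ is not recursively axiomatizable.
\end{corollary}

\begin{proof}
Let $\psi^*$ be the sentence
\[\psi\ \wedge\ Q_\alpha x\,(x=x)\ \wedge\ \forall y\,\neg Q_\alpha x\,(x<y).\]
Its models are exactly the $\aleph_\alpha$--like models of $\psi$. Take a
new constant $d$, and consider the theory consisting of $\psi^*$, $N(d)$,
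and the sentences ``$d$ has at least $k$ predecessors'' for $k<\omega$. Each
finite subset of it has a model, but the whole theory has none.

Let $\psi^{**}$ be $\psi^*$ together with the recursion equations for $+$
and $\cdot$ on $N$. Let $\sigma$ be a sentence of arithmetic with an extra
unary predicate $U$. Then $\psi^{**}\to\sigma^N$ is valid if and only if
$(\omega,+,\cdot,U)\models\sigma$ for every $U\subseteq\omega$. The set of
such $\sigma$ is $\Pi^1_1$--complete.
\end{proof}

\section{The forcing}
We will force $\Cov_n$ for all finite $n$, and then show that $\Cov_\omega$
fails. The two models described in the introduction differ only in the size
of the approximations, so we treat them together.

\begin{hypothesis}
\label{hyp}
GCH holds, $\Lambda$ is a regular uncountable cardinal, and
$\langle\theta_n:n<\omega\rangle$ is a sequence of regular cardinals below
$\Lambda$ such that either
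\begin{enumerate}
\item[(A)] $\theta_n=\aleph_0$ for all $n$, or
\item[(B)] $\theta_n<\theta_{n+1}$ for all $n$.
\end{enumerate}
\end{hypothesis}

\begin{theorem}
\label{main}
Assume Hypothesis \ref{hyp}. There is a $\theta_0$--closed,
$\Lambda^+$--cc forcing notion $\bbP$ of size $\Lambda^+$ which preserves
cofinalities and forces the following.
\begin{enumerate}
\item[(a)] $\Cov_n(\Lambda^+,\mu,\theta_n)$ holds whenever $n<\omega$ and
  $\theta_0\leq\mu<\Lambda$.
\item[(b)] $\Cov_\omega(\mu^{++},\mu,\chi)$ fails whenever $\chi$ is
  regular, $\theta_0\leq\chi<\Lambda$, $\chi^{++}\leq\mu$ and, in case (B),
  $\chi<\sup_n\theta_n$.
\item[(c)] In case (A), $2^{\aleph_0}=\Lambda^+$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix disjoint sets $\bX$ (of points) and $\bY$ (of lines) with
$|\bX|=\Lambda$ and $|\bY|=\Lambda^+$. Let $\cR$ be the set of regular
cardinals in $[\theta_0,\Lambda]$, and let
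$I=\{(n,\xi):n<\omega,\ \xi<\theta_n\}$.

{\em A condition\/} $p\in\bbP$ consists of sequences
$\langle E^p_\kappa:\kappa\in\cR\rangle$ and
$\langle F^p_{n,\xi}:(n,\xi)\in I\rangle$ satisfying the following demands.
\begin{enumerate}
\item[$(*)_1$] $E^p_\kappa\subseteq\bX\times\bY$, $|E^p_\kappa|<\kappa$, and
  $E^p_\kappa\subseteq E^p_{\kappa'}$ for $\kappa<\kappa'$.
\item[$(*)_2$] $F^p_{n,\xi}=(F^p_{n,\xi,0},F^p_{n,\xi,1})$ is an $n$--loose
  pair of subsets of $E^p_{\theta_n}$.
\item[$(*)_3$] For each $\kappa\in\cR$ there are fewer than $\kappa$ indices
  $(n,\xi)$ such that $\theta_n\leq\kappa$ and
  $F^p_{n,\xi}\neq(\emptyset,\emptyset)$.
\end{enumerate}
{\em The order\/} is given by letting $p\leq q$ if and only if
\begin{enumerate}
\item[$(*)_4$] $E^p_\kappa\subseteq E^q_\kappa$ and
  $F^p_{n,\xi,j}\subseteq F^q_{n,\xi,j}$ for all $\kappa,n,\xi,j$, and
\item[$(*)_5$] if $\kappa\in\cR$ and two distinct lines occur in
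  $E^p_\kappa$, then they have the same common points in $E^q_\kappa$ as in
  $E^p_\kappa$.
\end{enumerate}
Unions of conditions are always taken coordinatewise. The union of an
increasing sequence of length $<\theta_0$ is an upper bound for it, by
Observation \ref{obs}(1). A condition is determined by fewer than $\Lambda$
pieces of data: the members of $E^p_\Lambda$, the least level at which each
appears, and the sets $F^p_{n,\xi,j}$ to which each belongs. So
$|\bbP|=\Lambda^+$.
\medskip

Let $\chi\in\cR$. The {\em lower part\/} of a condition $p$ consists of the
$E^p_\kappa$ with $\kappa\leq\chi$ and the $F^p_{n,\xi}$ with
$\theta_n\leq\chi$. The remaining coordinates form its {\em upper part}. Let
$\bbP^{>\chi}$ be the set of upper parts, ordered by $(*)_4$ and $(*)_5$. In
a generic extension $\bW$ by $\bbP^{>\chi}$ let $E^*$ be the union of the
relations $E^u_{\chi^+}$ for $u$ in the generic filter. (If $\chi=\Lambda$,
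then $\bW=\bV$ and we put $E^*=\bX\times\bY$.) In $\bW$ let $\bbQ$ be the
set of lower parts $p$ with $E^p_\chi\subseteq E^*$, again ordered by
$(*)_4$ and $(*)_5$.

\begin{claim}
\label{factor}
\begin{enumerate}
\item The forcing notion $\bbP^{>\chi}$ is $\chi^+$--closed.
\item Two distinct lines have at most $\chi$ common points in $E^*$.
\item The forcing notion $\bbP$ embeds densely into
  $\bbP^{>\chi}*\name{\bbQ}$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of the Claim]
We may assume that $\chi<\Lambda$. For (1) take unions.

If two lines occur in $E^*$, then both occur in $E^u_{\chi^+}$ for some $u$
in the generic filter. By $(*)_5$, their common points in $E^*$ are already
common points in $E^u_{\chi^+}$. This gives (2).

For (3), send a condition to the pair of its parts. This map preserves and
reflects the order. Given $(u,\name{v})$, use (1) to find $u'\geq u$ which
decides $\name{v}$, say as $v$, and satisfies
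$E^v_\chi\subseteq E^{u'}_{\chi^+}$. Then $u'$ and $v$ are the two parts of
a condition in $\bbP$. So the range is dense.
\end{proof}

In particular, $\bW$ has no new $\chi$--sequences of elements of $\bV$.
Hence $\chi^{<\chi}=\chi$ and $2^\chi=\chi^+$ in $\bW$. In the next two
claims we work in $\bW$. For $p\in\bbQ$ let $\supp(p)$ be the set of points
and lines which appear in $E^p_\chi$; it has size $<\chi$. All our maps will
send points to points and lines to lines. If such a map $\Phi$ is one-to-one
on $\supp(p)$, then $\Phi(p)$ is the result of applying it to all the
coordinates of $p$.

\begin{claim}
\label{fold}
Let $T$ be a finite set, and for $t\in T$ let $p_t\in\bbQ$ and
$\supp(p_t)\subseteq S_t\subseteq\bX\cup\bY$. Put $r=\bigcup_{t\in T}p_t$.
Let $q\in\bbQ$ and let $\Phi$ be a map defined on $\bigcup_{t\in T}S_t$.
Assume that for each $t\in T$:
\begin{enumerate}
\item[(i)] $\Phi$ is one-to-one on $S_t$, $\Phi(p_t)\in\bbQ$ and
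  $\Phi(p_t)\leq q$;
\item[(ii)] every point which lies in $E^r_\chi$ on two distinct lines from
  $S_t$ belongs to $S_t$.
\end{enumerate}
Then for each $(n,\xi)$ no line occurs in both $F^r_{n,\xi,0}$ and
$F^r_{n,\xi,1}$, and $\Phi$ is constant on every $F^r_{n,\xi}$--tied set of
size at most $n$. If there are no such tied sets for any $(n,\xi)$, then
$r\in\bbQ$ and $p_t\leq r$ for all $t\in T$.
\end{claim}

\begin{proof}[Proof of the Claim]
The map $\Phi$ sends each coordinate of $r$ into the same coordinate of $q$.
So the first assertion follows from Observation \ref{obs}(2). If there are
no such tied sets, then $r$ satisfies $(*)_2$. Demands $(*)_1$, $(*)_3$ and
$E^r_\chi\subseteq E^*$ are preserved by finite unions, so $r\in\bbQ$.

It remains to check $(*)_5$ for $p_t$ and $r$. Let $y\neq y'$ occur in
$E^{p_t}_\kappa$ and let $x$ lie on both in $E^r_\kappa$. By (ii) we have
$x\in S_t$. The lines $\Phi(y),\Phi(y')$ are distinct and occur in
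$E^{\Phi(p_t)}_\kappa$, and $\Phi(x)$ lies on both in $E^q_\kappa$. Since
$\Phi(p_t)\leq q$, the point $\Phi(x)$ lies on both in
$E^{\Phi(p_t)}_\kappa$. As $\Phi$ is one-to-one on $S_t$, the point $x$ lies
on $y$ and $y'$ in $E^{p_t}_\kappa$.
\end{proof}

\begin{claim}
\label{twins}
\begin{enumerate}
\item Let $p,p'\in\bbQ$ and $D=\supp(p)\cap\supp(p')$. Suppose that a
  bijection $\pi:\supp(p)\longrightarrow\supp(p')$ fixes $D$ pointwise and
  $\pi(p)=p'$. Suppose also that no point of
  $(\supp(p)\cup\supp(p'))\setminus D$ lies in $E^*$ on two distinct lines
  from $D$. Then $p$ and $p'$ are compatible.
\item The forcing notion $\bbQ$ satisfies the $\chi^+$--cc.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of the Claim]
(1)\quad We apply Claim \ref{fold} to $p,p'$ and their supports, with $q=p$
and $\Phi={\rm id}\cup\pi^{-1}$. To check (ii), suppose that
$x\notin\supp(p)$ lies in $E^r_\chi$ on two distinct lines from $\supp(p)$.
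Both incidences belong to $p'$, so both lines are in $D$, contrary to our
assumption. The case of $p'$ is symmetric.

Suppose that $w$ is $F^r_{n,\xi}$--tied and $|w|\leq n$. Since $\Phi$ is
constant on $w$, we have $w=\{x,\pi(x)\}$ for some
$x\in\supp(p)\setminus D$. For $j<2$ let $y_j$ be a line through $x$ and
$\pi(x)$ in $F^r_{n,\xi,j}$. Then $y_0\neq y_1$. The incidence $(x,y_j)$
belongs to $p$ and the incidence $(\pi(x),y_j)$ belongs to $p'$, so
$y_j\in D$. Thus $x$ lies on two distinct lines from $D$, a contradiction.
\medskip

\noindent (2)\quad Consider $\chi^+$ many conditions. As
$\chi^{<\chi}=\chi$, we may assume that their supports form a
$\Delta$--system with a root $D$, and that any two of the conditions are
isomorphic by a map fixing $D$ pointwise. By Claim \ref{factor}(2), at most
$\chi$ points lie in $E^*$ on two distinct lines from $D$. So all but $\chi$
many of the supports contain no such point outside $D$. Now use (1).
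\end{proof}

Taking $\chi=\Lambda$ we see that $\bbP$ is $\Lambda^+$--cc.

\begin{claim}
\label{positive}
The forcing notion $\bbP$ preserves cofinalities and forces (a) and (c).
\end{claim}

\begin{proof}[Proof of the Claim]
Suppose that a regular cardinal $\kappa$ gets cofinality $\chi<\kappa$. Then
$\chi$ is regular in $\bV$. We cannot have $\chi<\theta_0$, since $\bbP$ is
$\theta_0$--closed, and we cannot have $\chi>\Lambda$, by the
$\Lambda^+$--cc. So $\chi\in\cR$. By Claim \ref{factor}(1) the cofinality of
$\kappa$ in $\bW$ is larger than $\chi$, and by Claim \ref{twins}(2) it
remains so after forcing with $\bbQ$. This is a contradiction.

Let $G\subseteq\bbP$ be generic, and put $E=\bigcup_{p\in G}E^p_{\theta_0}$
and $F_{n,\xi}=\bigcup_{p\in G}F^p_{n,\xi}$. Each pair $F_{n,\xi}$ is
$n$--loose. Let $p$ be a condition and $y$ a line. If a point $x$ does not
appear in $E^p_\Lambda$, then adding $(x,y)$ to all the sets $E^p_\kappa$
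gives a stronger condition. Hence $|E^y|=\Lambda$. Next, suppose that
$y\neq y'$, $(x,y),(x,y')\in E^p_{\theta_0}$ and $n<\omega$. By $(*)_3$ there
is $\xi<\theta_n$ with $F^p_{n,\xi}=(\emptyset,\emptyset)$. Replacing this
coordinate by $(\{(x,y)\},\{(x,y')\})$ gives a stronger condition. So for
every $n$ the relation $E$ and the pairs $F_{n,\xi}$, $\xi<\theta_n$,
satisfy clause (b) of Definition \ref{cov}.

Let $\theta_0\leq\mu<\Lambda$. By the factorization at $\chi=\mu^+$, every
subset of $\bX$ of size $\mu$ is contained in a set from $\bV$ of size
$\mu^+$. Since $\mu^+$ stays regular, it is even contained in a set from
$\bV$ of size $\mu$. So for each line $y$ there is a set
$X_y\in([\bX]^\mu)^\bV$ with $|X_y\cap E^y|=\mu$. There are only $\Lambda$
such sets in $\bV$, so $\Lambda^+$ many lines share the same set $X$.
Restricting $E$ and the pairs $F_{n,\xi}$ to $X$ and to these lines, we get
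$\Cov_n(\Lambda^+,\mu,\theta_n)$.

Finally, assume (A), so $I$ is countable. For distinct lines $y,y'$, the
same density arguments give an index $(n,\xi)$ such that $y$ occurs in
$F_{n,\xi,0}$ and $y'$ occurs in $F_{n,\xi,1}$. Then $y'$ does not occur in
$F_{n,\xi,0}$. So the map sending $y$ to
$\{(n,\xi):y\mbox{ occurs in }F_{n,\xi,0}\}$ is one-to-one, and
$2^{\aleph_0}\geq\Lambda^+$. Counting names gives $2^\Lambda=\Lambda^+$.
\end{proof}

We turn to (b). Fix $\chi$ and $\mu$ as there, put $\nu=\mu^{++}$, and work
in the model $\bW$ associated with $\chi$. Note that $(\mu^+)^\chi=\mu^+$ in
$\bW$. Suppose towards a contradiction that some $p^*\in\bbQ$ forces that a
relation $\name{A}\subseteq\mu\times\nu$ and pairs
$\name{K}_i=(\name{K}_{i,0},\name{K}_{i,1})$, $i<\chi$, witness
$\Cov_\omega(\nu,\mu,\chi)$. To keep them apart from the members of $\bX$
and $\bY$, we denote the points and the lines of these names by $a$ and $b$.

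For $b<\nu$ let $A_b$ be the set of all $a<\mu$ such that some condition
above $p^*$ forces $(a,b)\in\name{A}$. Then $|A_b|=\mu$. Call a set
$S\subseteq\bX\cup\bY$ {\em closed\/} if it contains every point which lies
in $E^*$ on two distinct lines from $S$. For $b<\nu$ and $a\in A_b$ choose
\begin{itemize}
\item a condition $p_{a,b}\geq p^*$ forcing $(a,b)\in\name{A}$,
\item for $i<\chi$ and $j<2$, an antichain $\cB^{i,j}_{a,b}$ which is maximal
  among the conditions above $p^*$ forcing $(a,b)\in\name{K}_{i,j}$,
\item a closed set $S_{a,b}$ of size $\chi$ which includes the supports of
  $p_{a,b}$ and of all members of these antichains, and
\item an enumeration $\langle z_\alpha(a,b):\alpha<\chi\rangle$ of $S_{a,b}$
  without repetitions.
\end{itemize}
The set $S_{a,b}$ exists by Claims \ref{factor}(2) and \ref{twins}(2). Use
the enumeration to transfer to $\chi$ the division of $S_{a,b}$ into points
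and lines, the restriction of $E^*$, the condition $p_{a,b}$ and the
sequence of antichains $\cB^{i,j}_{a,b}$. We call the result the {\em
type\/} of $(a,b)$. Types belong to $\cH(\chi^+)$, so there are at most
$\chi^+$ of them.

\begin{claim}
\label{grid}
There are distinct $a_k$ (for $k<\omega$), distinct $b_l$ (for $l<\omega$)
and sets $J_0,J_1\subseteq\chi$ with the following properties. For all $k,l$
we have $a_k\in A_{b_l}$, all the pairs $(a_k,b_l)$ have the same type, and
\begin{enumerate}
\item[$(\boxdot)$] $z_\alpha(a_k,b_l)=z_\beta(a_{k'},b_{l'})$ if and only if
\[\alpha=\beta\ \wedge\ (\alpha\in J_0\Rightarrow k=k')\ \wedge\
(\alpha\in J_1\Rightarrow l=l').\]
\end{enumerate}
\end{claim}

\begin{proof}[Proof of the Claim]
Let $M$ be an elementary submodel of a sufficiently large $\cH(\vartheta)$
such that $|M|=\mu^+$, $\mu\subseteq M$, ${}^\chi M\subseteq M$, and $M$
contains the functions chosen above. Then $\cH(\chi^+)\subseteq M$. Pick
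$b\in\nu\setminus M$.

We have $|A_b|\geq\chi^{++}$ and $(\chi^+)^\chi=\chi^+$. So the
$\Delta$--system lemma and counting give distinct $a_k\in A_b$ (for
$k<\omega$) and sets $J_0,J_1\subseteq\chi$ such that
\begin{enumerate}
\item[$(\alpha)$] all the pairs $(a_k,b)$ have the same type,
\item[$(\beta)$] $z_\alpha(a_k,b)=z_\beta(a_{k'},b)$ if and only if
  $\alpha=\beta$ and $(\alpha\in J_0\Rightarrow k=k')$,
\item[$(\gamma)$] $J_1=\{\alpha<\chi:z_\alpha(a_k,b)\notin M\}$ for every $k$.
\end{enumerate}
We choose $b_l\in M\cap\nu$ by induction on $l$. Given $b_{l'}$ for $l'<l$,
let
\[Z_l=\{z_\alpha(a_k,b):k<\omega,\ \alpha\in\chi\setminus J_1\}\cup
\bigcup\{S_{a_k,b_{l'}}:k<\omega,\ l'<l\}.\]
This is a subset of $M$ of size at most $\chi$, so $Z_l\in M$. We require
that $b_l$ differs from the earlier choices and that for all $k$:
\begin{itemize}
\item $a_k\in A_{b_l}$, the pair $(a_k,b_l)$ has the type from $(\alpha)$,
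  and $(\beta)$ holds with $b_l$ in place of $b$,
\item $z_\alpha(a_k,b_l)=z_\alpha(a_k,b)$ for $\alpha\in\chi\setminus J_1$,
\item $z_\alpha(a_k,b_l)\notin Z_l$ for $\alpha\in J_1$.
\end{itemize}
These demands are met by $b$. Their parameters belong to $M$; this includes
the sequence $\langle z_\alpha(a_k,b):k<\omega,\
\alpha\in\chi\setminus J_1\rangle$. By elementarity they are met by some
$b_l\in M$.

For $l=l'$ the equivalence $(\boxdot)$ is $(\beta)$. Let $l'<l$. If
$z_\alpha(a_k,b_l)=z_\beta(a_{k'},b_{l'})$, then this element is in $Z_l$
and so $\alpha\notin J_1$. For $\alpha\notin J_1$ we have
$z_\alpha(a_k,b_l)=z_\alpha(a_k,b_{l'})$, so again $(\boxdot)$ reduces to
$(\beta)$.
\end{proof}

From now on we write $z_\alpha(k,l)$, $S_{k,l}$, $p_{k,l}$ and
$\cB^{i,j}_{k,l}$ for the objects attached to $(a_k,b_l)$. By $(\boxdot)$,
each element $z_\alpha(k,l)$ determines its {\em index\/} $\alpha$. We say
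that $\alpha$ is {\em incident\/} with $\beta$ if
$(z_\alpha(k,l),z_\beta(k,l))\in E^*$; this does not depend on $k,l$. The
closedness of the sets $S_{k,l}$ gives:
\begin{enumerate}
\item[$(\boxtimes)$] if $t<2$ and $\alpha\in J_t$, then $\alpha$ is incident
  with at most one $\beta\notin J_t$.
\end{enumerate}
Indeed, suppose that $t=0$ and that $\beta,\beta'$ are two such indices. The
lines $z_\beta(0,0)$ and $z_{\beta'}(0,0)$ belong to the closed set
$S_{1,0}$. Hence $z_\alpha(0,0)\in S_{1,0}$, and so $\alpha\notin J_0$ by
$(\boxdot)$. For $t=1$ use $S_{0,1}$ instead.

The map $z_\alpha(0,0)\mapsto z_\alpha(0,1)$ carries $p_{0,0}$ to $p_{0,1}$
and fixes the closed set $S_{0,0}\cap S_{0,1}$ pointwise. So both supports
meet this closed set in the same set, namely in their intersection. By Claim
\ref{twins}(1), the conditions $p_{0,0}$ and $p_{0,1}$ have a common
extension. It forces that $a_0$ lies on both $b_0$ and $b_1$ in $\name{A}$.
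By clause (b) of Definition \ref{cov} and the maximality of our antichains,
there are $i<\chi$ and conditions $q,s_0,s_1$ such that
\[s_0\in\cB^{i,0}_{0,0},\qquad s_1\in\cB^{i,1}_{0,1},\qquad s_0\leq q,\qquad
s_1\leq q.\]
There is $n^*<\omega$ such that $F^q_{n,\xi}=(\emptyset,\emptyset)$ for all
coordinates of $q$ with $n>n^*$. In case (A) this follows from $(*)_3$. In
case (B) it follows from $\chi<\sup_n\theta_n$.

Let $m,H_0,H_1$ be given by Lemma \ref{wheel} for $n^*$. List the edges of
$H_0\cup H_1$ without repetitions as $\langle e_l:l<l^*\rangle$, and let the
{\em color\/} $\vare(l)<2$ be such that $e_l\in H_{\vare(l)}$. Put
$T=\{(k,l):l<l^*,\ k\in e_l\}$. For $(k,l)\in T$ let $s_{k,l}$ be the image
of $s_{\vare(l)}$ under the map
$z_\alpha(0,\vare(l))\mapsto z_\alpha(k,l)$. Since the types agree,
$s_{k,l}\in\cB^{i,\vare(l)}_{k,l}$. Thus
\begin{enumerate}
\item[$(\odot)$] $p^*\leq s_{k,l}$ and
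  $s_{k,l}\forces(a_k,b_l)\in\name{K}_{i,\vare(l)}$.
\end{enumerate}

\begin{claim}
\label{amalg}
The union $r=\bigcup_{(k,l)\in T}s_{k,l}$ is a condition stronger than all
the $s_{k,l}$.
\end{claim}

\begin{proof}[Proof of the Claim]
For $(k,l)\in T$ and $\alpha<\chi$ put
\[\Phi\big(z_\alpha(k,l)\big)=z_\alpha(0,\vare(l)).\]
This is well defined by $(\boxdot)$: if $z_\alpha(k,l)=z_\alpha(k',l')$ and
$l\neq l'$, then $\alpha\notin J_1$ and $z_\alpha(0,0)=z_\alpha(0,1)$. The
map $\Phi$ is one-to-one on each of the closed sets $S_{k,l}$, and
$\Phi(s_{k,l})=s_{\vare(l)}\leq q$. So Claim \ref{fold} applies, and it
suffices to show that there is no $F^r_{n,\xi}$--tied set of size at most
$n$.

Suppose that $w$ is such a set. Then $n\leq n^*$. The map $\Phi$ is constant
on $w$, so all points of $w$ have the same index $\alpha$. Below, a link
means a link of $F^r_{n,\xi}$ contained in $w$. For each $j$--link fix a
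line witnessing it, and fix $(k,l),(k',l')\in T$ such that the two
incidences belong to the coordinate $(n,\xi,j)$ of $s_{k,l}$ and of
$s_{k',l'}$, respectively. By $(\boxdot)$, the two points and the line are
\[z_\alpha(k,l)\neq z_\alpha(k',l')\qquad\mbox{and}\qquad
z_\beta(k,l)=z_\beta(k',l')\]
for some $\beta$, and $\alpha$ is incident with $\beta$. We say that the
link has {\em line index\/} $\beta$ and {\em uses the colors\/}
$\vare(l),\vare(l')$. Applying $\Phi$ we get:
\begin{enumerate}
\item[$(\otimes)_1$] if a $j$--link has line index $\beta$ and uses the
  color $\vare$, then the line $z_\beta(0,\vare)$ occurs in $F^q_{n,\xi,j}$.
\end{enumerate}
For $t<2$ let $\beta_t$ be the index outside $J_t$ with which $\alpha$ is
incident, provided that $\alpha\in J_t$ and such an index exists. It is
unique by $(\boxtimes)$. Otherwise $\beta_t$ is undefined. The two points of
a link are distinct, so either $\alpha\in J_0$ and $k\neq k'$, or
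$\alpha\in J_1$ and $l\neq l'$. Since the line is the same, $\beta\notin J_0$
in the first case and $\beta\notin J_1$ in the second. Hence
\begin{enumerate}
\item[$(\otimes)_2$] every link has line index $\beta_0$ or $\beta_1$.
\end{enumerate}
Recall that there are both $0$--links and $1$--links, and that no line
occurs in both $F^q_{n,\xi,0}$ and $F^q_{n,\xi,1}$.
\medskip

\noindent{\sc Case 1:}\quad $\alpha\in J_1$.\\
Then $z_\alpha(0,0)\neq z_\alpha(0,1)$. As $\Phi$ is constant on $w$, all
links use one and the same color. By $(\otimes)_1$, a $0$--link and a
$1$--link never have the same line index. So by $(\otimes)_2$ the indices
$\beta_0,\beta_1$ are both defined and distinct, and for some $j<2$ all
$j$--links have line index $\beta_0$ and all $(1-j)$--links have line index
$\beta_1$. In particular $\alpha\in J_0\cap J_1$, so each point
$z_\alpha(k,l)$ of $w$ determines both $k$ and $l$.

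By $(\boxtimes)$ we have $\beta_0\in J_1$ and $\beta_1\in J_0$. Therefore
the two points of a $j$--link have the same $l$, and the two points of a
$(1-j)$--link have the same $k$. Both kinds of links connect $w$, so $k$ and
$l$ are constant on $w$. Thus $|w|=1$, a contradiction.
\medskip

\noindent{\sc Case 2:}\quad $\alpha\notin J_1$.\\
Then $\beta_1$ is undefined, so all links have line index $\beta_0$ and
$\alpha\in J_0$. The map $z_\alpha(k,l)\mapsto k$ is well defined and
one-to-one on $w$. Let $w'$ be the image of $w$.

By $(\otimes)_1$, no color is used both by a $0$--link and by a $1$--link.
So there are colors $\vare_0\neq\vare_1$ such that $j$--links use only the
color $\vare_j$. Again by $(\otimes)_1$ we have
$z_{\beta_0}(0,0)\neq z_{\beta_0}(0,1)$, so $\beta_0\in J_1$. Therefore
$l=l'$ for every link. Since $k\neq k'$ and $k,k'\in e_l$, a $j$--link is
mapped onto the edge $e_l\in H_{\vare_j}$. Hence $w'$ induces connected
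subgraphs of both $H_0$ and $H_1$. But $2\leq|w'|\leq n^*$, contrary to the
choice of these graphs.
\end{proof}

By $(\odot)$, the condition $r$ is stronger than $p^*$ and forces that for
every edge $e_l=\{k,k'\}$ the points $a_k,a_{k'}$ lie on $b_l$ in
$\name{K}_{i,\vare(l)}$. The graphs $H_0$ and $H_1$ are connected, so $r$
forces that $\{a_0,\ldots,a_m\}$ is $\name{K}_i$--tied. But $p^*$ forces
that $\name{K}_i$ is $\omega$--loose. This contradiction proves (b).
\end{proof}

\begin{corollary}
\label{corA}
Assume GCH and let $\Lambda$ be a regular uncountable cardinal. Then some
cofinality preserving forcing notion forces that $2^{\aleph_0}=\Lambda^+$
and
\begin{enumerate}
\item[(a)] for every uncountable limit cardinal
  $\aleph_\alpha<2^{\aleph_0}$, the sentence $\psi$ defines $\omega$ at
  $\aleph_\alpha$, and so $L(Q_\alpha)$ is neither countably compact nor
  recursively axiomatizable;
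\item[(b)] for singular $\aleph_\alpha$, the logic $L(Q_\alpha)$ is
  countably compact if and only if $\aleph_\alpha$ is a strong limit
  cardinal.
\end{enumerate}
\end{corollary}

\begin{proof}
Use Theorem \ref{main} in case (A), and let $\lambda\leq\Lambda$ be an
uncountable limit cardinal. Assumption (i) of Proposition \ref{defines}
holds with $\chi=\aleph_0$. For (ii), let $\chi<\lambda$ and
$\chi^{+3}\leq\mu<\lambda$. Then $\Cov_\omega(\mu^{++},\mu,\chi^+)$ fails
and $\mu^{++}<\lambda$, so $\Cov_\omega(\lambda,\mu,\chi)$ fails too. Now
(a) follows from Proposition \ref{defines} and Corollary \ref{logic}.

The forcing notion has size $\Lambda^+$ and is $\Lambda^+$--cc, so
$2^\kappa=\kappa^+$ still holds for $\kappa\geq\Lambda$. Hence the singular
cardinals above the continuum are strong limit cardinals, and Keisler's
theorem \cite{Ke68} applies to them. Together with (a) this gives (b).
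\end{proof}

\begin{corollary}
\label{corB}
Assume GCH. Let $\lambda=\aleph_\alpha$ be uncountable, $\cf(\lambda)=\omega$,
and let $\theta<\lambda$ be regular. Then some $\theta$--closed cofinality
preserving forcing notion forces that $2^\kappa=\kappa^+$ for all
$\kappa<\theta$ and that $\psi$ defines $\omega$ at $\lambda$. In the
extension, $L(Q_\alpha)$ is neither countably compact nor recursively
axiomatizable.
\end{corollary}

\begin{proof}
Use Theorem \ref{main} in case (B), with $\Lambda=\lambda^+$,
$\theta_0=\theta$ and $\sup_n\theta_n=\lambda$. Assumption (i) of
Proposition \ref{defines} holds with $\chi=\theta_n$. In (ii) we may
increase $\chi$ to a regular cardinal in $[\theta,\lambda)$ and then argue
as in Corollary \ref{corA}. By $\theta$--closure, cardinals below $\theta$
get no new subsets.
\end{proof}

\begin{corollary}
If ZFC is consistent, then the statements ``$L(Q_\omega)$ is countably
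compact'' and ``$L(Q_\omega)$ is recursively axiomatizable'' are both
independent of ZFC, and even of ZFC + CH.
\end{corollary}

\begin{proof}
Under GCH both hold by \cite{Ke68}. Both fail in the model of Corollary
\ref{corB} for $\lambda=\aleph_\omega$ and $\theta=\aleph_1$.
\end{proof}

A model with unary predicates $U_0,U_1$ has {\em type\/} $(\nu,\mu,\chi)$ if
its universe has size $\nu$, $|U_1|=\mu$ and $|U_0|=\chi$.

\begin{corollary}
\label{corthree}
In the model of Corollary \ref{corA}, suppose that $\chi$ is regular,
$\chi^{++}\leq\mu$ and $\mu^{++}\leq\nu\leq 2^{\aleph_0}$. Then the class of
models of type $(\nu,\mu,\chi)$ is not countably compact.
\end{corollary}

\begin{proof}
Consider the following first order theory. For each $y$, a function
$g(y,\cdot)$ maps $U_1$ one-to-one into $U_1$. The ranges $E^y$ of these
functions satisfy clause (b) of Definition \ref{cov} for a family of pairs
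indexed by $U_0$. For each $n<\omega$ there is an axiom saying that all
pairs of this one family are $n$--loose. By Theorem \ref{main}(a), every
finite part of the theory has a model of type $(\nu,\mu,\chi)$. A model of
the whole theory of this type would witness $\Cov_\omega(\nu,\mu,\chi)$,
which is impossible by Theorem \ref{main}(b).
\end{proof}

\section{Open questions}

\begin{problem}
Does ${\bf MA}+2^{\aleph_0}>\aleph_\omega$ imply that $L(Q_\omega)$ is
countably compact?
\end{problem}

\begin{problem}
The forcing notions of \cite{Sh:522} and \cite{RoSh} are ccc. Can a ccc
forcing notion over a model of GCH destroy the countable compactness of
$L(Q_\omega)$?
\end{problem}

\begin{problem}
Is it consistent that $L(Q_\omega)$ is countably compact but not recursively
axiomatizable?
\end{problem}

\end{document}
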